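\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Mob}{\mathrm{M\ddot{o}b}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sgn}{\mathrm{sgn}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\setminus}
\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hR}{\hat\R}
\newcommand{\hC}{\hat\C}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bx}{\boldsymbol{x}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

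\title[Wandering domains for Kleinian groups]
{Wandering domains for finitely generated Kleinian groups in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated discrete group of M\"obius
transformations of the $n$-sphere. When $n=2$, the finiteness theorem of
Ahlfors implies that no component of the domain of discontinuity of a
non-trivial $\Gamma$ is wandering. In this paper we show that this fails for
every $n \ge 3$. We construct a free group of finite rank whose domain of
discontinuity has infinitely many pairwise inequivalent components, each of
which is a round ball with trivial stabilizer. We also construct a closed
surface group with the same property. Both groups come from a theorem which
places a self-similar tree of tangent $2$-spheres inside a limit set.
\end{abstract}

\maketitle

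\section{Introduction}

Let $\Gamma$ be a {\it Kleinian group} acting on $\hR^n=\R^n\cup\{\infty\}$,
that is, a discrete subgroup of the group $\Mob(\hR^n)$ of orientation
preserving M\"obius transformations. It divides $\hR^n$ into the limit set
$\Lambda(\Gamma)$ and the domain of discontinuity $\Omega(\Gamma)$, and it
permutes the components of $\Omega(\Gamma)$. When $\Gamma$ is non-trivial, a
component is called {\it wandering} if its stabilizer in $\Gamma$ is trivial.
In this paper we settle the question whether a finitely generated Kleinian
group can have a wandering component.

On the Riemann sphere the answer is negative, by the following fundamental
result.

\begin{thm}[Ahlfors \cite{Ah}, see also \cite{Gr}]\label{ahlfors}
Let $\Gamma\subset\Mob(\hR^2)$ be a finitely generated non-elementary Kleinian
group. Then $\Omega(\Gamma)/\Gamma$ is a finite union of hyperbolic orbifolds
of finite area. In particular, the boundary of each component of
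$\Omega(\Gamma)$ is the limit set of its stabilizer, and no component is
wandering.
\end{thm}

Its counterpart for rational maps is the no wandering domains theorem of
Sullivan \cite{Su}.

Several parts of the finiteness theory are known to break down for $n\ge3$.
Kapovich and Potyagailo \cite{KP} found a finitely generated group in
$\Mob(\hR^3)$ such that a component of $\Omega(\Gamma)/\Gamma$ has infinitely
generated fundamental group. Related examples without parabolic elements are
due to Potyagailo \cite{Po1} and Bowditch--Mess \cite{BM}, and an example
isomorphic to a closed surface group is due to Potyagailo \cite{Po2}. Kapovich
\cite{Ka1} showed that there can be infinitely many cusps, and
Italiano--Martelli--Migliorini \cite{IMM} obtained infinitely many cusps of
maximal rank. A survey can be found in \cite[Section 10]{Ka2}. These results
concern the topology of the quotient, the number of cusps, and finite
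presentability. As far as we know, the existence of a wandering component has
remained open in every dimension $n\ge3$.

Our main result is that wandering components exist in all these dimensions,
even for free groups and surface groups.

\begin{thm}[Theorem \ref{main}]\label{intro-main}
For every $n\ge3$ there is a Kleinian group $\Gamma\subset\Mob(\hR^n)$, free
of finite rank, such that $\Omega(\Gamma)$ has infinitely many pairwise
$\Gamma$-inequivalent wandering components, each of which is a round ball.
There is also such a group isomorphic to the fundamental group of a closed
orientable surface.
\end{thm}

Thus $\Omega(\Gamma)/\Gamma$ has infinitely many components which are
conformally round balls, and every conclusion of Theorem \ref{ahlfors} fails.

Theorem \ref{intro-main} comes from a general way of prescribing a part of a
limit set. By a {\it necklace} we mean a rooted tree of round $2$-spheres in
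$\hR^n$ in which neighbors are tangent, other pairs are uniformly separated,
and the whole is generated by finitely many rational M\"obius transformations.
A necklace {\it avoids} an open set if uniform neighborhoods of its spheres are
disjoint from that set. See Definition \ref{necklace} for the precise
conditions.

\begin{thm}[Theorems \ref{free} and \ref{closed}]\label{intro-necklace}
Let $n\ge3$, and suppose that a necklace in $\hR^n$ avoids a non-empty open
set $U$. Then there is a Kleinian group $\Gamma$ such that $\Lambda(\Gamma)$
contains the necklace and $\gamma(U)\cap U=\emptyset$ for every
$\gamma\in\Gamma\sm\{\id\}$. One can take $\Gamma$ to be a free group of finite
rank or a closed surface group.
\end{thm}

We apply this to a necklace in a half-space which accumulates at every point
of the boundary hyperplane. The opposite half-space is then a wandering
component.

Let us explain how a finitely generated group can carry an infinite tree. On
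each sphere we put a fibered subgroup of $\PSL_2(\Z[i])$, but only the fiber
subgroup is included in $\Gamma$. The fiber subgroup has the whole sphere as
its limit set, and its quotient $3$-manifold is an infinite cyclic cover, whose
sheets are numbered by an integer $x$. We glue finitely many of these covers
along their cusps. The fibrations are chosen to run at different speeds on the
two sides of a cusp, so that crossing the cusp changes $x$ to $mx+a$. The
digits of $x$ in base $m$ then record a path from the root of the tree, while
the glued space has the homotopy type of a compact surface.

Several ingredients have a history. The use of fiber subgroups in higher
dimensions goes back to \cite{KP}. Edelman-Mu\~noz and Zshornack \cite{EZ}
obtained surface subgroups of higher dimensional lattices by doubling a fibered
$3$-manifold along its cusps. Surfaces assembled from fibers with unequal
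speeds occur in the work of Rubinstein and Wang \cite{RW} on graph manifolds.
Storing information by affine maps on residue classes is familiar from Conway
\cite{Co}. Our proof of discreteness is a ping-pong argument in the manner of
the Klein--Maskit combination theorems \cite{Mas}. The one deep result that we
quote is the virtual fibering theorem of Agol \cite{Ag}.

We remark that our groups contain parabolic elements. We do not know whether
Theorem \ref{intro-main} holds for purely loxodromic groups, and we have no
useful bound on the rank of $\Gamma$.

The plan of the paper is the following. Section 2 collects basic facts. In
Section 3 we find fibered subgroups of $\PSL_2(\Z[i])$ with prescribed behavior
at finitely many cusps. In Section 4 we combine them and prove Theorem
\ref{intro-necklace}. In Section 5 we construct an explicit necklace and deduce
Theorem \ref{intro-main}.

\section{Preliminaries}

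In this section we fix our terminology and state the results that we quote.
General references are Beardon \cite{Be} and Maskit \cite{Mas}. From now on
$n\ge3$.

\subsection{Poincar\'e extensions.}
We write $\R^n=\C\times\R^{n-2}$ and identify $\hC$ with
$(\C\times\{0\})\cup\{\infty\}$. The group $\PSL_2(\C)$ is embedded in
$\Mob(\hR^n)$ by letting
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ act as
\begin{equation}\label{ext}
(z,y)\mapsto
\frac{\bigl((az+b)\overline{(cz+d)}+a\bar c\,|y|^2,\ y\bigr)}
{|cz+d|^2+|c|^2|y|^2}.
\end{equation}
The same formula gives the action on $\HH^3=\{(z,t):z\in\C,\ t>0\}$. Hence the
map
$$
\pi:\hR^n\sm\hC\to\HH^3,\qquad \pi(z,y)=(z,|y|)
$$
is $\PSL_2(\C)$-equivariant. Horoballs are always open. If $c\ne0$, the above
matrix takes the horoball $\{t>r\}$ to a Euclidean ball of diameter
$1/(r|c|^2)$.

\subsection{Beads.}
A {\it cusp point} is a point of $\Q(i)\cup\{\infty\}$. For each cusp point $p$
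we fix a primitive vector $\bp=(p_1,p_2)\in\Z[i]^2$ with $p=p_1/p_2$, and put
$$
V_p=\{u_p(s):s\in\Q(i)\},\qquad u_p(s)\,\bx=\bx+s\det(\bp,\bx)\,\bp .
$$
This is the group of unipotent elements of $\PSL_2(\Q(i))$ which fix $p$. It is
a $2$-dimensional vector space over $\Q$, and $V_\infty$ is the group of
translations by elements of $\Q(i)$. A {\it lattice} in $V_p$ is a subgroup
isomorphic to $\Z^2$.

Let $\RR\subset\Mob(\hR^n)$ be the group of elements which map
$\Q^n\cup\{\infty\}$ onto itself. It contains $\PSL_2(\Q(i))$ by \eqref{ext}. A
{\it bead} is a $2$-sphere of the form $F(\hC)$ with $F\in\RR$, and $F$ is
called a {\it chart} of the bead. Two beads are {\it tangent} at $p$ if they
meet only at $p$ and have the same tangent plane there. For $p=\infty$ this
means that they are distinct parallel planes.

\begin{lem}\label{tangent}
Let $f\in\RR$, and suppose that $f(\hC)$ is tangent to $\hC$ at $p=f(\infty)$.
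Then $p$ is a cusp point and $fV_\infty f^{-1}=V_p$. Moreover, if $H_p$ and
$H_\infty$ are sufficiently large horoballs in $\HH^3$ centered at $p$ and
$\infty$, then
$$
\pi^{-1}(H_p)\cup f(\pi^{-1}(H_\infty))=\hR^n\sm\{p\}.
$$
\end{lem}

\begin{proof}
The point $p$ is rational and lies on $\hC$, so it is a cusp point. After
composing $f$ with an element of $\PSL_2(\Q(i))$ we may assume $p=\infty$. Then
$f$ is a similarity preserving $\Q^n$, and $f(\C)$ is parallel to $\C$. The
linear part of $f$ thus preserves $\C\cap\Q^n=\Q(i)$, which gives
$fV_\infty f^{-1}=V_\infty$. The two sets in the last assertion are the
complements in $\R^n$ of closed Euclidean neighborhoods of the planes $\C$ and
$f(\C)$. The widths of these neighborhoods tend to $0$ as the horoballs grow,
and so they are eventually disjoint.
\end{proof}

\subsection{Kleinian groups.}
We use two standard facts. First, suppose that a group $\Gamma$ acts by M\"obius
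transformations, and that a non-empty open set $U$ satisfies
$\gamma(U)\cap U=\emptyset$ for all $\gamma\ne1$. Then the action is faithful,
its image is a Kleinian group, and $U\subset\Omega(\Gamma)$. If moreover $U$ is
connected and $\bd U\subset\Lambda(\Gamma)$, then $U$ is a component of
$\Omega(\Gamma)$ with trivial stabilizer. Second, if $G\subset\PSL_2(\C)$ is
discrete of finite covolume, every non-trivial normal subgroup of $G$ has limit
set $\hC$.

\subsection{Fibered classes.}
Let $\Delta=\PSL_2(\Z[i])$, and let $G$ be a torsion-free subgroup of finite
index. Removing from $\HH^3$ a $\Delta$-invariant family of small horoballs
centered at the cusp points, we obtain a simply connected space $X$ with one
boundary plane $E_p$ for each cusp point $p$. The quotient $X/G$ is a compact
$3$-manifold. A homomorphism $\phi:G\to\Q$ is {\it fibered} if a positive
multiple of it is induced by a fibration of $X/G$ over the circle. In this case
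$X/\ker\phi$ is the product of a compact surface with $\R$, and the restriction
of $\phi$ to any subgroup of finite index is fibered.

\begin{thm}\label{agol}
Let $G$ be a torsion-free subgroup of finite index in $\Delta$.
\begin{enumerate}
\item {\rm(Thurston \cite{Th})} The fibered homomorphisms form an open subset
of $\Hom(G,\Q)$.
\item {\rm(Agol \cite[Corollary 2.3 and Theorem 5.1]{Ag})} For every non-zero
$\phi\in\Hom(G,\Q)$ there is a subgroup $G'\subset G$ of finite index such that
$\phi|_{G'}$ is a limit of fibered elements of $\Hom(G',\Q)$.
\end{enumerate}
\end{thm}

\subsection{Notations.}
\begin{itemize}
\item A finite dimensional $\Q$-vector space $V$ has the topology induced from
$V\otimes\R$, and $V^*=\Hom(V,\Q)$.
\item For an integer $N\ge3$, $\Delta(N)\subset\Delta$ is the principal
congruence subgroup of level $N$. We represent its elements by matrices
congruent to the identity modulo $N$. It is torsion-free and normal in
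$\Delta$, and the stabilizer in it of a cusp point $p$ is
$\{u_p(s):s\in N\Z[i]\}$.
\item $d(v,w)$ is the distance between vertices $v,w$ of a tree.
\end{itemize}

\section{Groups in $\Mob(\hR^2)$}

In this section we prepare the groups which will be placed on the beads.
Throughout, $P$ is a non-empty finite set of cusp points.

\subsection{Homology of cusps}

The cusp subgroups at the points of $P$ become homologically independent in a
congruence subgroup. The proof counts intersections with totally geodesic
surfaces, following the method of Millson \cite{Mi}.

\begin{lem}\label{psi}
There are an integer $N_0\ge3$ and a homomorphism
$$
\psi:\Delta(N_0)\to\bigoplus_{p\in P}V_p
$$
whose restriction to $\Delta(N_0)\cap V_p$ is the inclusion into the summand
$V_p$, for every $p\in P$.
\end{lem}

\begin{proof}
It suffices to construct the $p$-component of $\psi$ on $\Delta(N)$, for each
$p\in P$ and all large $N$. Since $\Delta$ is transitive on cusp points, we may
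assume $p=\infty$.

Consider the Hermitian forms
$$
h(x_1,x_2)=\alpha|x_1|^2+2\,\re(\beta x_1\bar x_2)+\delta|x_2|^2
$$
with $\alpha,\delta\in\Z$, $\beta\in\Z[i]$ and $|\beta|^2-\alpha\delta=1$. To
$h$ we attach the function $\tilde h(z,t)=(h(z,1)+\alpha t^2)/t$ on $\HH^3$. The
function attached to $h\circ g$ is $\tilde h\circ g$. The zero set of $\tilde h$
is a hemisphere of radius $1/|\alpha|$ and center $-\bar\beta/\alpha$ if
$\alpha\ne0$, and the vertical plane $2\,\re(\beta z)+\delta=0$ if $\alpha=0$.
Hence these zero sets form a locally finite family, and only those with
$\alpha=0$ meet $\{t>1\}$.

Let $\beta_0$ be $1$ or $i$. Choose a form $h_0$ with coefficients
$(0,\beta_0,\delta_0)$ such that $h_0(\bq)\ne0$ for all
$q\in P\sm\{\infty\}$. Let $N\ge3$ be larger than all the integers
$|h_0(\bq)|$, and let $\mathcal O$ be the $\Delta(N)$-orbit of $h_0$. For
$\xi,\eta\in\HH^3$ put
$$
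c(\xi,\eta)=\sum_{h\in\mathcal O}
\bigl(\sgn\tilde h(\eta)-\sgn\tilde h(\xi)\bigr).
$$
This is a finite sum. It is $\Delta(N)$-invariant and satisfies
$c(\xi,\eta)+c(\eta,\zeta)=c(\xi,\zeta)$. Therefore $\theta(g)=c(\xi,g\xi)$ does
not depend on $\xi$, and $\theta:\Delta(N)\to\Z$ is a homomorphism.

Let $q\in P\sm\{\infty\}$, and let $k\in\SL_2(\Z[i])$ have first column $\bq$.
For $h\in\mathcal O$, the first coefficient of $h\circ k$ is
$h(\bq)\equiv h_0(\bq)\not\equiv0\pmod N$. Thus no $\tilde h$ with
$h\in\mathcal O$ has a zero in the $V_q$-invariant horoball $k(\{t>1\})$, and so
$\theta=0$ on $\Delta(N)\cap V_q$.

If $h\in\mathcal O$ has $\alpha=0$, then $|\beta|=1$ and
$\beta\equiv\beta_0\pmod N$, so that $\beta=\beta_0$. Now compute $\theta$ on
the translation by $s\in N\Z[i]$, using a point $\xi\in\{t>1\}$ with
$\tilde h_0(\xi)=0$. If $\re(\beta_0s)=0$, every term vanishes. If
$\re(\beta_0s)>0$, every term is non-negative and the term of $h_0$ is positive.
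Hence $\theta$ restricts to a non-zero rational multiple of $\re(\beta_0s)$. A
$\Q(i)$-linear combination of the two homomorphisms obtained from $\beta_0=1$
and $\beta_0=i$ is the required map to $\Q(i)\cong V_\infty$.
\end{proof}

\subsection{Fibrations with given values on cusps}

We say that $\ell=(\ell_p)\in\bigoplus_{p\in P}V_p^*$ is {\it realizable} if
there are a torsion-free subgroup $\Delta'\subset\Delta$ of finite index and a
fibered homomorphism $\phi:\Delta'\to\Q$ which agrees with $\ell_p$ on
$\Delta'\cap V_p$ for every $p\in P$.

\begin{lem}\label{dense}
The realizable elements form an open and dense subset of
$\bigoplus_{p\in P}V_p^*$.
\end{lem}

\begin{proof}
We regard each $\ell$ as a linear form on $\bigoplus V_p$. By Lemma \ref{psi},
$\ell\circ\psi$ agrees with $\ell_p$ on $\Delta(N_0)\cap V_p$.

Suppose that $\ell$ is realized by $\phi:\Delta'\to\Q$. For all small $\ell'$,
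the homomorphism $\phi+\ell'\circ\psi$ on $\Delta'\cap\Delta(N_0)$ is fibered by
Theorem \ref{agol}\,(1), and it realizes $\ell+\ell'$. This proves openness.

Next let $\ell\ne0$ be arbitrary. By Theorem \ref{agol}\,(2), the restriction of
$\ell\circ\psi$ to some subgroup $\Delta'$ of finite index is a limit of fibered
homomorphisms. Their restrictions to the lattices $\Delta'\cap V_p$ define
realizable elements converging to $\ell$.
\end{proof}

\subsection{Subgroups with given cusps}

The horoballs in the next lemma may be very large, and they may overlap one
another.

\begin{lem}\label{separate}
Let $\Delta'\subset\Delta$ be a subgroup of finite index, and for each $p\in P$
let $H_p$ be a horoball centered at $p$. Then there are lattices
$L_p^0\subset V_p$ with the following property. For any lattices
$L_p\subset L^0_p$ $(p\in P)$ there is a torsion-free subgroup $G\subset\Delta'$
of finite index such that
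\begin{enumerate}
\item $\Stab_G(p)=L_p$ for every $p\in P$;
\item if $p,q\in P$, $g\in G$ and $g(H_p)\cap H_q\ne\emptyset$, then
$g\in L_qL_p$;
\item distinct points of $P$ are not $G$-equivalent.
\end{enumerate}
\end{lem}

\begin{proof}
Write $H_p=k_p(\{t>r_p\})$, where $k_p\in\SL_2(\Z[i])$ has first column $\bp$.
The lower left entry of $k_q^{-1}gk_p$ is $\det(\bq,g\bp)$. Hence, by 2.1, there
is a constant $R$ such that $g(H_p)\cap H_q\ne\emptyset$ implies
$|\det(\bq,g\bp)|\le R$. We may also assume that $|\det(\bq,\bp)|\le R$ for all
$p,q\in P$. Let $N_0$ and $\psi$ be as in Lemma \ref{psi}. Let $N>2R$ be a
multiple of $N_0$ and of all the integers $N_0|\det(\bq,\bp)|^2$ with $p\ne q$.
Put $L^0_p=V_p\cap\Delta'\cap\Delta(N)$ and
$$
G=\Delta'\cap\Delta(N)\cap\psi^{-1}\Bigl(\bigoplus_{p\in P}L_p\Bigr).
$$
The image of $\psi$ is finitely generated, so it contains $\bigoplus L_p$ with
finite index. Thus $G$ has finite index, and (1) follows from Lemma \ref{psi}.

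Let $g,p,q$ be as in (2), and put $D=\det(\bq,\bp)$. Since
$\det(\bq,g\bp)\equiv D\pmod N$ and $N>2R$, we have $\det(\bq,g\bp)=D$. If
$p=q$, this says that $g$ fixes $p$, and so $g\in L_p$. Suppose $p\ne q$. Then
$g\bp-\bp=\lambda\bq$ for some $\lambda$, and $\lambda\in N\Z[i]$ because $\bq$
is primitive. The element $u=u_q(\lambda/D)$ lies in $\Delta(N_0)$ and takes
$\bp$ to $g\bp$. Hence $v=u^{-1}g\in\Delta(N_0)\cap V_p$. The components of
$\psi(g)=\psi(u)+\psi(v)$ in $V_q$ and $V_p$ are $u$ and $v$. As $g\in G$, we
obtain $u\in L_q$ and $v\in L_p$, which proves (2).

Finally, if $g(p)=q$ then $g=uv$ with $u\in L_q$ and $v\in L_p$ by (2). Thus
$p=u^{-1}(q)=q$, which proves (3).
\end{proof}

\section{Groups in $\Mob(\hR^n)$}

We now define the configurations which will be placed in a limit set.

\begin{defn}[necklace]\label{necklace}
A {\it necklace} consists of a rooted tree $T$ with at least two vertices, a
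partition of its vertices into finitely many {\it types}, and a bead $\Sigma_v$
with a chart $F_v$ for each vertex $v$, subject to the following conditions.
\begin{itemize}
\item[(N1)] No other vertex has the type of the root. A vertex and its children
have pairwise distinct types. The set of types of the children of $v$ depends
only on the type of $v$. For a child $w$ of $v$, the map $F_v^{-1}F_w$ depends
only on the types of $v$ and $w$.
\item[(N2)] If $w$ is a child of $v$, then $\Sigma_w$ is tangent to $\Sigma_v$
at $F_w(\infty)$. For a fixed $v$, these points are distinct from one another
and from $F_v(\infty)$.
\item[(N3)] There is an open neighborhood $W$ of $\hC$ in $\hR^n$ such that
$F_v(W)\cap F_w(W)=\emptyset$ whenever $d(v,w)\ge2$.
\end{itemize}
The necklace {\it avoids} an open set $U$ if $W$ can be chosen so that, in
addition, $F_v(W)\cap U=\emptyset$ for every $v$.
\end{defn}

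The main result of this section is the following.

\begin{thm}\label{free}
Suppose that a necklace avoids a non-empty open set $U$. Then there are a
Kleinian group $\Gamma\subset\Mob(\hR^n)$, free of finite rank, and an element
$\tau\in\Mob(\hR^n)$ such that
\begin{enumerate}
\item the sets $\gamma\tau^j(U)$, where $(\gamma,j)\in\Gamma\times\Z$, are
pairwise disjoint;
\item $\tau^j(\Sigma_v)\subset\Lambda(\Gamma)$ for every $j\in\Z$ and every
vertex $v$.
\end{enumerate}
\end{thm}

We construct $\Gamma$ in 4.1 and 4.2, and prove the theorem in 4.3.

\subsection{Groups on the beads}

After applying an element of $\RR$, we may assume that the chart of the root is
the identity. In particular $U\cap W=\emptyset$. We number the types
$0,1,\dots,m-1$, where $0$ is the type of the root; note that $m\ge2$. We write
$a\to b$ if a vertex $v$ of type $a$ has a child $w$ of type $b$, and we then put
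$$
f_{ab}=F_v^{-1}F_w,\qquad p_{ab}=f_{ab}(\infty).
$$
Let $P_a=\{\infty\}\cup\{p_{ab}:a\to b\}$. By (N2) and Lemma \ref{tangent}, the
points listed here are distinct cusp points. Note that $P_0$ has at least two
elements.

For each $p\in P:=\bigcup_aP_a$ we choose a horoball $H_p$ centered at $p$, and
put $C_p=\pi^{-1}(H_p)$. The set $\pi(\hR^n\sm W)$ is compact. By this and Lemma
\ref{tangent}, we can take the horoballs so large that
\begin{gather}
\hR^n\sm W\subset C_p\quad\text{for every }p\in P,\label{big}\\
C_{p_{ab}}\cup f_{ab}(C_\infty)=\hR^n\sm\{p_{ab}\}\quad\text{whenever }a\to b.
\label{cover}
\end{gather}

\begin{lem}\label{groups}
There are torsion-free subgroups $G_a\subset\Delta$ of finite index, fibered
homomorphisms $\phi_a:G_a\to\Z$, and a lattice $L\subset V_\infty$ with the
following properties, where $L_{a,p}=\Stab_{G_a}(p)$.
\begin{enumerate}
\item $L_{a,\infty}=L$, and $L_{a,p_{ab}}=f_{ab}Lf_{ab}^{-1}$ whenever $a\to b$.
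\item $\phi_b(u)=m\,\phi_a(f_{ab}uf_{ab}^{-1})$ whenever $a\to b$ and $u\in L$.
\item If $p,q\in P_a$, $g\in G_a$ and $g(C_p)\cap C_q\ne\emptyset$, then
$g\in L_{a,q}L_{a,p}$.
\item Distinct points of $P_a$ are not $G_a$-equivalent.
\end{enumerate}
\end{lem}

\begin{proof}
For each type $a$, consider the linear map
$(V_\infty^*)^m\to\bigoplus_{p\in P_a}V_p^*$ which sends
$(\ell_0,\dots,\ell_{m-1})$ to the element with components
$$
\ell_a\ \text{ at }\infty,\qquad
u\mapsto\frac1m\,\ell_b(f_{ab}^{-1}uf_{ab})\ \text{ at }p_{ab}.
$$
It is well defined by Lemma \ref{tangent}. It is surjective, hence open, because
$a$ and the types $b$ with $a\to b$ are distinct. By Lemma \ref{dense}, the
preimage of the set of realizable elements is open and dense. We choose
$(\ell_0,\dots,\ell_{m-1})$ in the intersection of these $m$ preimages, and
realize its images by fibered homomorphisms $\phi_a:\Delta_a\to\Q$. Multiplying
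everything by one positive integer, we may assume that all $\phi_a$ take values
in $\Z$.

Apply Lemma \ref{separate} to $\Delta_a$ and the horoballs $H_p$, $p\in P_a$, to
obtain lattices $L^0_{a,p}$. Finitely many lattices in $V_\infty$ intersect in a
lattice. So there is a lattice $L$ with $L\subset L^0_{a,\infty}$ for all $a$,
and $f_{ab}Lf_{ab}^{-1}\subset L^0_{a,p_{ab}}$ whenever $a\to b$. Lemma
\ref{separate} now gives subgroups $G_a\subset\Delta_a$ satisfying (1), (3) and
(4). Both sides of (2) are equal to $\ell_b(u)$.
\end{proof}

We write $L_p$ for $L_{a,p}$ when the type is clear. This group preserves $C_p$.
We also note that
\begin{equation}\label{rootjump}
g(U)\subset W\quad\text{for every }g\in G_0\sm\{\id\}.
\end{equation}
Indeed, suppose that $z\in U$ and $g(z)\notin W$. By \eqref{big}, both $z$ and
$g(z)$ lie in $C_p$ for every $p\in P_0$. By Lemma \ref{groups}\,(3), $g$ lies in
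$L_p$ for two distinct points $p$, and hence $g=\id$.

\subsection{Routes}

A {\it state} is a pair $(a,x)$ of a type $a$ and an integer $x$. We make the
states into a graph by declaring that
$$
(b,\,mx+a)\ \text{ is a child of }\ (a,x)\quad\text{whenever }a\to b.
$$
A state $(b,y)$ has at most one parent, since $y=mx+a$ determines $x$ and $a$.
It also has only finitely many ancestors. Otherwise their second coordinates
would eventually be constantly $0$ or constantly $-1$. Their types would then
eventually be constant, whereas $a\to a$ is excluded by (N1).

Therefore each component of the graph is a rooted tree. It is isomorphic, with
its types, to the subtree of $T$ formed by a vertex and its descendants. A state
of type $0$ has no parent. Its component is a copy of $T$, and contains no other
state of type $0$.

We allow two kinds of moves between states. Each has a {\it value} in
$\Mob(\hR^n)$.
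\begin{itemize}
\item A {\it jump} $g\in G_a$ leads from $s=(a,x)$ to
$s\cdot g=(a,x+\phi_a(g))$. Its value is $g$.
\item A {\it step} is an oriented edge of the graph. The step from $(a,x)$ to
its child $(b,mx+a)$ has value $f_{ab}$, {\it initial port} $p_{ab}$ and {\it
terminal port} $\infty$. The reverse step has value $f_{ab}^{-1}$, initial port
$\infty$ and terminal port $p_{ab}$.
\end{itemize}
A {\it route} $\rho$ is a finite sequence of consecutive moves. Its value
$|\rho|$ is the product of the values of its moves, written from left to right
in the order in which they occur.

If $s,s'$ lie in the same component, let $F_{ss'}$ be the value of the edge path
from $s$ to $s'$. It equals $F_v^{-1}F_w$ for the corresponding vertices $v,w$
of $T$. Hence Definition \ref{necklace} gives
\begin{equation}\label{apart}
\begin{aligned}
F_{ss'}(W)\cap W&=\emptyset\quad\text{if }d(s,s')\ge2,\\
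F_{ss'}(U)\cap W&=\emptyset\quad\text{if $s'$ has type }0.
\end{aligned}
\end{equation}

Let $e$ be a step from $s$ to $s'$ with initial port $p$ and terminal port $q$.
Then $|e|(q)=p$, and \eqref{cover} gives
\begin{equation}\label{cover2}
C_p\cup|e|(C_q)=\hR^n\sm\{p\}.
\end{equation}
Let $u\in L_p$ and $u'=|e|^{-1}u|e|\in L_q$. By Lemma \ref{groups}\,(2), there
is a step $e'$ from $s\cdot u$ to $s'\cdot u'$ with the same value and the same
ports as $e$. Replacing the route $u\,e'$ by $e\,u'$, or conversely, is called a
{\it slide}.

Two routes are {\it equivalent} if they are related by the following operations
and their inverses: a slide; replacing consecutive jumps $g,g'$ by $gg'$;
deleting a jump $\id$; deleting a step followed by its reverse. Equivalent
routes have the same ends and the same value. We define $\Gamma$ to be the group
of equivalence classes of routes from $s_0=(0,0)$ to itself. It acts on $\hR^n$
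through the values.

\begin{lem}\label{surface}
The group $\Gamma$ is the fundamental group of a compact connected surface $S$
with non-empty boundary. In particular, it is free of finite rank.
\end{lem}

\begin{proof}
Let $X$ and $E_p$ be as in 2.4. For each type $a$, let $Y_a$ be the quotient of
$\Z\times X$ by the relation
$$
(x+\phi_a(g),\,\xi)\sim(x,\,g\xi)\qquad(g\in G_a).
$$
It has one component for each of the finitely many cosets of $\phi_a(G_a)$ in
$\Z$. Each component is a copy of $X/\ker\phi_a$, and so is the product of a
compact surface with $\R$. For $p\in P_a$, let $\bd_pY_a$ be the image of
$\Z\times E_p$. It is a union of boundary annuli of $Y_a$, and it is the quotient
of $\Z\times E_p$ by $L_{a,p}$. By Lemma \ref{groups}\,(4), these unions are
disjoint for distinct $p$.

For $a\to b$, choose a homeomorphism $\eta:E_{p_{ab}}\to E_\infty$ which
conjugates $f_{ab}uf_{ab}^{-1}$ to $u$ for all $u\in L$. By Lemma
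\ref{groups}\,(1) and (2), the map
$$
(x,\xi)\mapsto(mx+a,\,\eta(\xi))
$$
induces a homeomorphism of $\bd_{p_{ab}}Y_a$ onto a union of components of
$\bd_\infty Y_b$. For a fixed $b$ and distinct $a$ these images are disjoint,
because $\phi_b(L)\subset m\Z$. Let $Y$ be obtained from $\bigsqcup Y_a$ by all
these gluings. Each boundary annulus is used at most once. Hence $Y$ is homotopy
equivalent to the compact surface obtained by gluing the fibers along the
corresponding boundary circles, and the boundary annuli of $Y$ correspond to the
boundary circles of this surface.

Fix an interior point $o\in X$, and identify the state $(a,x)$ with the point
$(x,o)$ of $Y_a$. The homotopy classes of paths in $Y_a$ between states are
exactly the jumps, $g$ being represented by a path from $(x,o)$ to $(x,go)$. For
$a\to b$, fix a point $\xi\in E_{p_{ab}}$. We represent the step from $(a,x)$ to
$(b,mx+a)$ by a path from $(x,o)$ to $(x,\xi)$, followed by a path from
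$(mx+a,\eta(\xi))$ to $(mx+a,o)$. The homotopy classes of paths in
$\bd_{p_{ab}}Y_a$ between the points $(x,\xi)$ are given by the elements of
$L_{a,p_{ab}}$, and the relations which they impose are the slides. By the van
Kampen theorem for groupoids, equivalence classes of routes are therefore the
same as homotopy classes of paths in $Y$ between states. In particular
$\Gamma=\pi_1(Y,s_0)$. The component of $s_0$ has non-empty boundary, since
nothing is glued to $\bd_\infty Y_0$.
\end{proof}

\subsection{Discreteness}

Along with $U$, we keep track of a family of balls. They will be used only in
4.4, to close up the surface $S$.

For $r>0$ let $B_\infty=\{(x_1,\dots,x_n)\in\R^n:x_n>r\}$, and put
$B_{g(\infty)}=g(B_\infty)$ for $g\in\Delta$. By \eqref{ext} the stabilizer of
$\infty$ in $\Delta$ preserves $B_\infty$, so this defines an open round ball
$B_c$ for every cusp point $c$. We have $\pi(B_\infty)\subset\{t>r\}$, and
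$\pi(B_c)\subset\{t<1/r\}$ for $c\ne\infty$. Since any cusp point can be moved to
$\infty$ by $\Delta$, we can fix $r$ so large that the balls $B_c$ are pairwise
disjoint and
\begin{equation}\label{balls}
B_c\cap C_p=\emptyset\quad\text{whenever }p\in P\text{ and }c\ne p.
\end{equation}
As $P$ has at least two points, \eqref{big} shows that every $B_c$ lies in $W$.

Let $s$ be a state of type $a$. A cusp point is {\it occupied} at $s$ if it has
the form $g(p)$, where $g\in G_a$ and $p$ is the initial port of a step starting
at $s\cdot g$. Otherwise it is {\it vacant} at $s$. Note that $c$ is vacant at
$s\cdot g$ if and only if $g(c)$ is vacant at $s$. The {\it test points} at $s$
are the points of the balls $B_c$ with $c$ vacant at $s$, together with the
points of $U$ if $s$ has type $0$. No test point lies on $\hC$.

A route is {\it reduced} if no equivalent route has fewer steps. This property
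passes to subroutes and is preserved by slides.

\begin{lem}\label{pingpong}
Let $\rho=e_1g_1\cdots e_kg_k$, $k\ge1$, be a reduced route starting at $s$,
where the $e_i$ are steps and the $g_i$ are jumps, possibly trivial. Let $p_i$
be the initial port of $e_{i+1}$. Let $z$ be a test point at the end of $\rho$,
and put $y=|\rho|(z)$. Then the following hold.
\begin{enumerate}
\item There is a state $s'\ne s$ in the component of $s$ such that either
$y\in F_{ss'}(W)$, or $s'$ has type $0$ and $y\in F_{ss'}(U)$. If $k\ge2$ and
$g_1=\id$, one can take $d(s,s')\ge2$.
\item $y\in C_{p_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $k$, and assume (2) for routes with fewer steps.

(1) For $i=1,2,\dots$ in turn, as long as $i<k$ and $g_i\in L_{p_i}$, we slide
$g_i$ across $e_{i+1}$ and absorb it into $g_{i+1}$. This does not change the
ports. Let $j$ be the index at which the process stops, and keep the same
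notation for the new route. Then $g_1=\dots=g_{j-1}=\id$, and either $j=k$ or
$g_j\notin L_{p_j}$. If $k\ge2$ and $g_1$ was trivial at the outset, then
$j\ge2$.

Since the route is reduced, the edge path $e_1\cdots e_j$ does not backtrack. It
therefore ends at a state $s'$ with $d(s,s')=j$. We have
$$
y=F_{ss'}(g_j(w)),\qquad w=|e_{j+1}g_{j+1}\cdots e_kg_k|(z).
$$
Suppose $j<k$. Then $w\in C_{p_j}$ by induction. As $g_j\notin L_{p_j}$, Lemma
\ref{groups}\,(3) gives $g_j(w)\notin C_{p_j}$, and so $g_j(w)\in W$ by
\eqref{big}. Suppose next $j=k$, so that $w=z$. If $z$ lies in a ball $B_c$, then
$g_k(z)\in B_{g_k(c)}\subset W$. If $z\in U$, then $s'$ has type $0$, and by
\eqref{rootjump} either $g_k(z)\in W$ or $g_k(z)=z\in U$. This proves (1) for all
routes with $k$ steps.

(2) Let $q$ be the terminal port of $e_1$, and now put
$w=|e_2g_2\cdots e_kg_k|(z)$. Then $w=z$ if $k=1$, and $w\in C_{p_1}$ by induction
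if $k\ge2$. In both cases $w\notin\hC$. Hence $g_1(w)\ne q$, and
$y=|e_1|(g_1(w))\ne p_0$. If $g_1(w)\notin C_q$, then $y\in C_{p_0}$ by
\eqref{cover2}. So we assume that $g_1(w)\in C_q$.

Let $k=1$. If $z\in B_c$ with $c$ vacant at the end of $\rho$, then $g_1(c)$ is
vacant at the end of $e_1$. But $g_1(c)=q$ by \eqref{balls}, and $q$ is occupied
there. Hence $\rho$ ends at a state of type $0$ and $z\in U\subset C_q$. By Lemma
\ref{groups}\,(3), $g_1\in L_q$. A slide turns $\rho$ into $u\,e_1'$ with
$u\in L_{p_0}$, and $|e_1'|(z)\notin W$ by \eqref{apart}.

Let $k\ge2$. Then $g_1\in L_qL_{p_1}$ by Lemma \ref{groups}\,(3). Slide the first
factor to the left across $e_1$, and the second to the right across $e_2$. This
turns $\rho$ into $u\rho'$, where $u\in L_{p_0}$ and $\rho'$ is a reduced route of
the form in the lemma, with $k$ steps and trivial first jump. By (1) applied to
$\rho'$, and by \eqref{apart}, we have $|\rho'|(z)\notin W$.

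In either case $y\in u(\hR^n\sm W)\subset u(C_{p_0})=C_{p_0}$.
\end{proof}

\begin{lem}\label{test}
Let $\rho$ be a route from $s$ to $s^*$. Suppose that $|\rho|$ takes a test point
$z^*$ at $s^*$ to a test point $z$ at $s$. Then $\rho$ is equivalent to a single
jump $g$. If one of $z,z^*$ lies in $U$, then both do, and $g=\id$.
\end{lem}

\begin{proof}
We may assume that $\rho=g_0e_1g_1\cdots e_kg_k$ is reduced. Suppose that
$k\ge1$, and let $p_0$ be the initial port of $e_1$. By Lemma
\ref{pingpong}\,(2), $g_0^{-1}(z)\in C_{p_0}$. If $z\in B_c$, then \eqref{balls}
gives $c=g_0(p_0)$, which is occupied at $s$. Hence $s$ has type $0$ and
$z\in U\subset C_{p_0}$. By Lemma \ref{groups}\,(3) we have $g_0\in L_{p_0}$, and
after a slide we may assume $g_0=\id$. Let $s'\ne s$ be given by Lemma
\ref{pingpong}\,(1). As $s$ is the only state of type $0$ in its component, we
must have $z\in F_{ss'}(W)$. Then $F_{s's}(U)$ meets $W$, contrary to
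\eqref{apart}.

Thus $k=0$. The jump $g=g_0$ permutes the balls $B_c$, which are disjoint from
$U$. So if one of $z,z^*$ lies in $U$ then both do, and $g=\id$ by
\eqref{rootjump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Choose $\tau\in G_0$ with $\phi_0(\tau)\ne0$. Suppose that $\gamma\in\Gamma$ and
$\gamma\tau^j(U)\cap\tau^l(U)\ne\emptyset$. The route $\tau^{-l}\gamma\tau^j$ leads
from $s_0\cdot\tau^l$ to $s_0\cdot\tau^j$, and its value takes a point of $U$ to a
point of $U$. By Lemma \ref{test} it is equivalent to the trivial route. Its ends
therefore coincide, so $j=l$, and then $\gamma$ is trivial. This proves (1). By
2.3, $\Gamma$ acts faithfully as a Kleinian group, and by Lemma \ref{surface} it is
free of finite rank.

Let $v$ be a vertex of type $a$. The component of $s_0\cdot\tau^j$ is a copy of
$T$. The jump $\tau^j$, followed by the edge path to the copy of $v$, is a route
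$\rho$ from $s_0$ with value $\tau^jF_v$. For each $g\in\ker\phi_a$ the route
$\rho g\rho^{-1}$ is closed. Hence $\Gamma$ contains the conjugate of $\ker\phi_a$
by $\tau^jF_v$. The limit set of this subgroup is
$\tau^jF_v(\hC)=\tau^j(\Sigma_v)$, and (2) follows.
\end{proof}

\subsection{Closed surface groups}

We now double the surface $S$, using inversions in the balls at the vacant cusp
points.

\begin{thm}\label{closed}
Theorem \ref{free} remains true if $\Gamma$ is required to be isomorphic to the
fundamental group of a closed orientable surface instead of a free group.
\end{thm}

\begin{proof}
Let $\Gamma$, $\tau$, $S$ and $Y$ be as above. Consider the pairs $(\rho,c)$, where
$\rho$ is a class of routes starting at $s_0$ and $c$ is vacant at the end of
$\rho$. Let $I$ be the set of these pairs modulo the relation
$(\rho g,c)\sim(\rho,g(c))$ for jumps $g$. The universal cover of $(Y,s_0)$ is a
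union of copies of $X$, and $\rho$ determines one such copy. Its boundary plane
$E_c$ is glued to another copy exactly when $c$ is occupied at the end of $\rho$.
Hence $I$, as a $\Gamma$-set, is the set of boundary components of this universal
cover. Its orbits correspond to the boundary circles of $S$, and suitable orbit
representatives have stabilizers generated by boundary loops
$\gamma_1,\dots,\gamma_l$.

To $\iota=(\rho,c)\in I$ we attach the ball $B(\iota)=|\rho|(B_c)$. Suppose that it
meets the ball attached to $(\rho',c')$. By Lemma \ref{test}, $\rho^{-1}\rho'$ is
equivalent to a jump $g$. Then $B_{g(c')}$ meets $B_c$, so $g(c')=c$, and the two
pairs define the same element of $I$. Thus the balls $B(\iota)$ are pairwise
disjoint. By Lemma \ref{test} again, they are disjoint from all the sets
$\gamma\tau^j(U)$.

Let $K$ be the free product of groups of order two indexed by $I$. Let the
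generator indexed by $\iota$ act as the inversion in $\bd B(\iota)$. This extends
the action of $\Gamma$ to an action of $K\rtimes\Gamma$. The inversion in
$\bd B(\iota)$ maps every open set disjoint from $B(\iota)$ into $B(\iota)$. By
induction on length, a non-trivial reduced word in $K$ maps each $\gamma\tau^j(U)$
into one of the balls. Therefore property (1) of Theorem \ref{free} holds for
$K\rtimes\Gamma$.

By the description of $I$, we have
$$
K\rtimes\Gamma\cong
\langle\,\Gamma,\sigma_1,\dots,\sigma_l:\
\sigma_i^2=[\sigma_i,\gamma_i]=1\,\rangle .
$$
This is the orbifold fundamental group of $S$ with mirrored boundary. The
elements which preserve the orientation of $\hR^n$ are those with an even number
of letters $\sigma_i$, and they form the fundamental group of the double of $S$. If
the double is not orientable, we pass to its orientable double cover. The
resulting group satisfies (1), and so it is Kleinian. It contains a subgroup of
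finite index of $\Gamma$, and so it satisfies (2).
\end{proof}

\section{A necklace accumulating on a hyperplane}

In this section we construct a necklace in the half-space $\{x_n>0\}$. We first
build a finite tree of beads in a box, and then tile the half-space with copies
of the box.

\subsection{Beads in a box}

For $z\in\Z[i]$, let $Q_z\subset\C$ be the closed unit square centered at $z$ with
sides parallel to the axes. For a unit edge $e$ of the standard grid on
$\Z^{n-2}$, let $S(z,e)$ be the $2$-sphere inscribed in the $3$-cube $Q_z\times e$.
It meets the boundary of this cube only at the centers of the six faces, which we
call its {\it poles}.

The sphere $S(z,e)$ is a bead, and it has a chart taking $\infty$ to any given
pole. Indeed, the inversion in the unit sphere centered at the pole takes it to a
rational translate of a coordinate $2$-plane. A rational translation and a
permutation of the coordinates take this plane to $\C$. The orientation can be
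corrected by changing the sign of $x_n$.

The cubes $Q_z\times e$ are cells of one cubical subdivision of $\R^n$. Hence two
distinct beads $S(z,e)$ and $S(z',e')$ meet if and only if their cubes share a
$2$-face, that is,
\begin{equation}\label{touch}
\begin{aligned}
&e=e'\ \text{ and }\ |z-z'|=1,\quad\text{or}\\
&z=z'\ \text{ and $e,e'$ have a common endpoint}.
\end{aligned}
\end{equation}
In this case they are tangent at a common pole. The {\it contact graph} of a family
of beads has the beads as vertices, two of them being joined when they meet.

Let $J=\{-1,0,1\}^{n-1}$, and put
$$
R=[-6,6]^{n-1}\times[4,12],\qquad \xi=(3,0,\dots,0,12),
$$
$$
h_j(x)=\frac x3+4\,(j,0)\qquad(j\in J).
$$

\begin{lem}\label{box}
There is a finite family $\mathcal S$ of beads $S(z,e)$ in $R$, with distinct
members $S_*$ and $S_j$ $(j\in J)$, such that
\begin{enumerate}
\item the contact graph of $\mathcal S$ is a tree, in which $S_*$ is a leaf not
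adjacent to any $S_j$;
\item $S_*\cap\bd R=\{\xi\}$ and $S_j\cap\bd R=\{h_j(\xi)\}$, and these points are
poles at which the tangent planes are parallel to $\C$;
\item no other member of $\mathcal S$ meets $\bd R$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $j=(j_1,j_2,j')$ with $j'\in\{-1,0,1\}^{n-3}$, and put
$z_j=1+4j_1+4j_2i$. Let
$$
Z=\{-3,-2,\dots,5\}\cup\{x+iy\in\Z[i]:x\in\{-3,1,5\},\ |y|\le4\}.
$$
When points at distance $1$ are joined, $Z$ is a tree. It contains $3$ and the nine
points $z_j$, which are different from $3$.

Choose a simple edge path $\alpha$ in the grid of $[-4,4]^{n-3}\times[8,12]$ which
starts at $(0,12)$, has no other vertex at height $12$, and passes through all the
points $(4j',8)$. For example, descend to height $9$, move to a corner, descend to
height $8$, and run through all the vertices at that height in a zigzag. If $n=3$,
then $\alpha$ is just the segment from $12$ to $8$. Let $e_{j'}$ be the edge by
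which $\alpha$ arrives at $(4j',8)$. These edges are pairwise disjoint. Let
$\beta_{j'}$ be the vertical path from $(4j',8)$ to $(4j',4)$. The family
$\mathcal S$ consists of
\begin{itemize}
\item the {\it spine}: $S(3,e)$ for the edges $e$ of $\alpha$;
\item a {\it comb} for each $j'$: $S(z,e_{j'})$ for $z\in Z$;
\item a {\it leg} for each $j$: $S(z_j,e)$ for the edges $e$ of $\beta_{j'}$.
\end{itemize}
By \eqref{touch}, the spine and the legs are paths in the contact graph, and each
comb is a copy of the tree $Z$. The comb of $j'$ shares the bead $S(3,e_{j'})$ with
the spine. The first bead of the leg of $j$ touches the bead $S(z_j,e_{j'})$. There
are no other contacts, so the contact graph is a tree.

Let $S_*$ be the first bead of the spine and $S_j$ the last bead of the leg of $j$.
The top pole of $S_*$ is $\xi$, and the bottom pole of $S_j$ is
$(1+4j_1,4j_2,4j',4)=h_j(\xi)$. Every other point of every bead lies in the interior
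of $R$.
\end{proof}

\subsection{Beads in the half-space}

Let $\mathcal H$ be the set of the maps
$$
x\mapsto3^k\bigl(x+12\,(l,0)\bigr)\qquad(k\in\Z,\ l\in\Z^{n-1}).
$$
The boxes $h(R)$, $h\in\mathcal H$, have disjoint interiors and fill $\{x_n>0\}$. If
$h$ has parameters $(k,l)$, then $hh_j$ has parameters $(k-1,3l+j)$. Thus every
element of $\mathcal H$ can be written as $hh_j$ in exactly one way.

Joining $h$ to $hh_j$ for all $h$ and $j$ makes $\mathcal H$ a tree. Indeed, each
vertex has only one neighbor with larger $k$, so there is no cycle. Passing
repeatedly to this neighbor eventually makes $l=0$, so the graph is connected.

\begin{lem}\label{half}
The beads $h(S)$, where $h\in\mathcal H$ and $S\in\mathcal S$, form a necklace which
avoids $U=\{x\in\R^n:x_n<0\}$. The closure of their union contains $\bd U$.
\end{lem}

\begin{proof}
Beads in different boxes can meet only on the boundaries of both boxes, and the map
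$h\mapsto h(\xi)$ is injective. By Lemma \ref{box}, the only contacts between
different boxes are therefore those of $h(S_j)$ with $hh_j(S_*)$, and these beads
are tangent at $hh_j(\xi)$. Since $\mathcal H$ and the contact graph of $\mathcal S$
are trees, the contact graph $T$ of all the beads is a tree. We take $S_*$ as its
root.

Put $\kappa(h)=0$ if $h=\id$, $\kappa(h)=1$ if $h(x)=3^kx$ with $k\ge1$, and
$\kappa(h)=2$ otherwise. We define the type of $h(S)$ to be $(S,\kappa(h))$. The bead
of the box $h(R)$ which is nearest to the root in $T$ is $h(S_0)$ if $\kappa(h)=1$,
and $h(S_*)$ otherwise. So $\kappa(h)$ determines which beads are children of which
inside the box. The children which lie in a different box from their parents are
the following.
\begin{itemize}
\item The bead $h(S_j)$ has the child $hh_j(S_*)$, of type $(S_*,2)$, except when
$\kappa(h)=1$ and $j=0$.
\item If $\kappa(h)\le1$, the bead $h(S_*)$ has the child $hh_0^{-1}(S_0)$, of type
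$(S_0,1)$.
\end{itemize}
It follows that a bead $h(S)$ of type $a$, other than the root, touches its parent at
$h(\xi_a)$, where the pole $\xi_a$ of $S$ depends only on $a$. For the type of the
root, let $\xi_a$ be a pole of $S_*$ which lies on no other bead; it exists because
the root has only two neighbors. For each type $a=(S,\kappa)$ choose a chart $\chi_a$
of $S$ with $\chi_a(\infty)=\xi_a$. We give the bead $v=h(S)$ of type $a$ the chart
$F_v=h\chi_a$.

We check (N1). The root is the only bead of type $(S_*,0)$. The types of a bead and
its children have distinct first coordinates, by Lemma \ref{box}\,(1) and the list
above. The types of the children are determined by the type of the parent. Finally,
for a child $w$ of type $b$ of a vertex $v$ of type $a$, we have
$F_v^{-1}F_w=\chi_a^{-1}f\chi_b$, where $f$ is $\id$, $h_j$ or $h_0^{-1}$ and is
determined by $a$ and $b$.

Condition (N2) holds by the choice of the points $\xi_a$, since three beads through
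one point would form a cycle in $T$.

We check (N3). Let $A^\varepsilon$ denote the open Euclidean
$\varepsilon$-neighborhood of a set $A$. Suppose that $h(R^1)$ meets $h'(R^1)$.
Comparing heights, we see that the ratio of $h^{-1}h'$ is $1/3$, $1$ or $3$. Its
translation part then lies in a bounded subset of $4\Z^{n-1}\times\{0\}$. So there
are only finitely many possibilities for $h^{-1}h'$. Consequently there is
$0<\varepsilon\le1$ such that $h(S^\varepsilon)$ and $h'((S')^\varepsilon)$ are
disjoint whenever the beads $h(S)$ and $h'(S')$ are disjoint. Thus (N3) holds with
$$
W=\bigcap_{a=(S,\kappa)}\chi_a^{-1}(S^\varepsilon).
$$
Moreover $F_v(W)\subset h(R^1)\subset\{x_n>0\}$ for $v=h(S)$, so the necklace avoids
$U$.

Every neighborhood of a point of $\bd U$ contains one of the boxes, and hence a
bead. This proves the last assertion.
\end{proof}

\subsection{Wandering components}

Combining Lemma \ref{half} with the results of Section 4, we obtain the main theorem.

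\begin{thm}\label{main}
For every $n\ge3$ there is a Kleinian group $\Gamma\subset\Mob(\hR^n)$, free of finite
rank, such that $\Omega(\Gamma)$ has infinitely many pairwise $\Gamma$-inequivalent
wandering components, each of which is a round ball. There is also such a group
isomorphic to the fundamental group of a closed orientable surface.
\end{thm}

\begin{proof}
Apply Theorem \ref{free} or Theorem \ref{closed} to the necklace and the half-space
$U$ of Lemma \ref{half}, and put $U_j=\tau^j(U)$ for $j\in\Z$. Each $U_j$ is a round
ball in $\hR^n$. By Theorem \ref{free}\,(1), these balls lie in $\Omega(\Gamma)$, have
trivial stabilizers, and are pairwise inequivalent. The set $\Lambda(\Gamma)$ is
closed, so by Theorem \ref{free}\,(2) and Lemma \ref{half} it contains $\bd U_j$.
Hence each $U_j$ is a component of $\Omega(\Gamma)$.
\end{proof}

\begin{rem}
The sphere $\bd U_j$ bounds a hyperplane of $\HH^{n+1}$ which is a boundary component
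of the convex hull of $\Lambda(\Gamma)$. Thus the convex core of $\HH^{n+1}/\Gamma$ has
infinitely many totally geodesic boundary components isometric to $\HH^n$, although
it has the homotopy type of a finite graph or of a closed surface.
\end{rem}

\end{document}
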